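\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\So}{\mathbb{S}^1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{defi}{Definition}[section]
\newtheorem{teo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{\bf Classification of Planar Hollow Vortices\\
with Surface Tension or Rigid Rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, at every Weber number, a steady planar hollow vortex with surface
tension and one boundary curve is a circle or one of the examples of Crowdy and
Wegmann. We also show that every rigidly rotating hollow vortex with one boundary
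curve is a circle or an H-state, and we classify the capillary drops around a
point vortex.
\end{abstract}

\section{Introduction}

A hollow vortex is a bubble around which an ideal planar fluid circulates. When
surface tension acts on its boundary $\gamma$, the curvature $\kappa$ of $\gamma$
and the Green function $\mathcal G=\log|z|+O(1)$ of its exterior satisfy
\begin{equation}\label{problem}
\kappa=b\,|\nabla \mathcal G|^2-c\qquad\text{on }\gamma ,
\end{equation}
for some constants $b>0$ and $c\in\R$. The same overdetermined problem describes
the equilibria of a charged conducting drop in two dimensions, see \cite{GNR} and
\cite{ZZ}. Crowdy \cite{C} and Wegmann and Crowdy \cite{WC} discovered that,
besides the circles, it has a family of solutions with $k$ lobes for every
$k\ge2$. They are the images of the unit circle by the maps
\begin{equation}\label{fka}
f_{k,a}(\zeta)=\frac1\zeta\,\frac{1+\mu^2a\zeta^k}{1+a\zeta^k},
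\qquad \mu=\frac{k+1}{k-1}.
\end{equation}

These curves appeared again in the work of Crowdy, Nelson and Krishnamurthy
\cite{CNK}, as the boundaries of the \emph{H-states}, which are rigidly rotating
hollow vortices without surface tension. The analogy between these two kinds of
flows has recently been studied by Kunz, Tanveer and Crowdy \cite{KTC}.

It is natural to ask whether there are other solutions. In support of a conjecture
of Crowdy and Wegmann, it is proved in \cite{N} that the circle is the only one
when the Weber number, a scale invariant form of $b$, is small. For Crapper's
periodic waves, which obey the same boundary condition, Okamoto \cite{O} obtained a
uniqueness theorem under a positivity assumption. But, as far as we know, the
solutions of (\ref{problem}) have not been classified at any Weber number for
which non-circular ones exist. Here we solve this problem for all Weber numbers:
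\emph{up to similarities, the circles and the embedded curves (\ref{fka}) are the
only smooth Jordan curves satisfying (\ref{problem})}. We assume no symmetry,
convexity or closeness to a known solution.

The idea comes from the classification of flat surfaces in $\mathbb H^3$ with
isolated singularities by Corro, Mart\'{\i}nez and Mil\'an \cite{CMM}. They
represent the surface on a punctured circular domain and observe that the boundary
condition forces a certain holomorphic function to be real on the boundary. That
function is then determined by its poles, and it determines the surface. We attach
to a hollow vortex a family of differential equations of the type which governs a
regular flat end, and we apply this argument twice, first in the conformal
parameter and then in the exponent of the equation at the end.

Section 2 gives a conformal representation which is common to capillary hollow
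vortices, rotating hollow vortices and capillary drops, and studies the associated
differential equations.

In Section 3 we recall the known examples and determine which ones are embedded.

Section 4 contains the classification theorems. It also shows that each Weber
number admits only finitely many shapes. An estimate for the differential
equations is left to the Appendix.

\section{Hollow vortices with one boundary curve}

Let $\gamma\subset\C$ be a smooth Jordan curve with exterior $\Omega$, length $L$
and enclosed area $A$. We denote by $T=dz/ds$ its counterclockwise unit tangent and
by $n=-iT$ its outer normal, so that $dT/ds=i\kappa T$. The functions in the next
definition are smooth up to $\gamma$. The fluid has density one and $\sigma>0$ is
the surface tension.

\begin{defi}
We say that $\gamma$ bounds
\begin{enumerate}
\item a \emph{capillary hollow vortex}, if there is a bounded holomorphic function
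$V$ on $\Omega$ (the complex velocity) such that $V dz$ is real along $\gamma$,
$\Gamma=\int_\gamma Vdz\neq0$, and $\sigma\kappa-\frac12|V|^2$ is constant on
$\gamma$;
\item a \emph{rotating hollow vortex}, if there is a function $\Psi$ on $\Omega$
such that $\Delta\Psi=2$, $\nabla\Psi-z$ is bounded, and $\Psi$ and $|\nabla\Psi|$
are constant on $\gamma$;
\item a \emph{capillary drop around a point vortex}, if $\gamma$ encloses $0$ and
there is a function $V$, holomorphic inside $\gamma$ except for a simple pole at
$0$, such that $Vdz$ is real along $\gamma$ and $\sigma\kappa+\frac12|V|^2$ is
constant on $\gamma$.
\end{enumerate}
\end{defi}

The second case is the model of \cite{CNK}, in which the boundary speed is constant
in the rotating frame. Here $\Psi$ is the normalized stream function in that frame.

Let $\D$ be the unit disc and let $f:\cD\to\overline\Omega\cup\{\infty\}$ be a
conformal map with $f(0)=\infty$. By the Kellogg--Warschawski theorem
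\cite[Theorems 3.5 and 3.6]{P}, $f$ is smooth up to $\So$ and $f'\ne0$ there. Thus
\[
h=-\zeta^2f'
\]
belongs to the class $\mathcal H$ of functions which are holomorphic in $\D$, and
smooth and without zeros on $\cD$. For any $h\in\mathcal H$ we write
\[
D=\zeta\frac{d}{d\zeta},\qquad P=\frac{Dh}{h},\qquad
\eta=\sqrt{h/h(0)},\quad \eta(0)=1,\qquad \rho(x)=|h(e^{ix})|.
\]
Observe that $P(0)=0$, and that $\partial_x=iD$ and $\rho_x=-\rho\Im P$ on $\So$.
When $h=-\zeta^2f'$, the curve $f(e^{ix})$ runs clockwise, and on $\So$ we have
\begin{equation}\label{geom}
i\zeta f'=-\rho\,T,\qquad \rho\,\kappa=1-\Re P,\qquad |\nabla\mathcal G|=1/\rho .
\end{equation}
Hence (\ref{problem}) is equivalent to
\begin{equation}\label{E}
1-\Re P=\frac b\rho-c\rho\qquad\text{on }\So .
\end{equation}
If $\rho$ is constant, then so is $h$, and $\gamma$ is a circle.

The following representation is essentially known. See \cite{C} and \cite{WC} for
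the capillary problems, \cite{CNK} and \cite{KTC} for their relation with vortices
without surface tension, and \cite{ABKT} for the quadratic differential used in the
second part.

\begin{teo}\label{rep}
\begin{enumerate}
\item $\gamma$ bounds a capillary hollow vortex if and only if $h=-\zeta^2f'$
satisfies (\ref{E}) with $b>0$ and $c\in\R$. In this case
$b=\Gamma^2/(8\pi^2\sigma)$.
\item If $\gamma$ bounds a rotating hollow vortex, then $h=-\zeta^2f'$ satisfies
(\ref{E}) for some $b,c\in\R$. The converse holds when $c\neq0$.
\item Let $g$ map $\D$ conformally onto the interior of $\gamma$, with $g(0)=0$.
Then $\gamma$ bounds a capillary drop around a point vortex if and only if $h=1/g'$
satisfies (\ref{E}) with $b,c>0$.
\end{enumerate}
\end{teo}

\begin{proof}
1. Near infinity, $V=V_\infty+\Gamma/(2\pi i z)+O(z^{-2})$. Along $\gamma$ we have
$V^2dz=|V|^2\,\overline T\,ds$, and $|V|^2$ is an affine function of $\kappa$.
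Since $\int_\gamma\overline Tds=\int_\gamma\kappa\overline Tds=0$, we get
$0=\int_\gamma V^2dz=2V_\infty\Gamma$, and so $V_\infty=0$. Therefore
\[
R=i\zeta f'\,(V\circ f)
\]
is holomorphic in $\D$. It is real on $\So$, so it equals the constant
$R(0)=-\Gamma/2\pi$. Thus $|V|=|\Gamma|/(2\pi\rho)$ on $\gamma$, which gives
(\ref{E}). For the converse, define $V$ by $R=-\Gamma/2\pi$.

2. The function $\varphi=\bar z-2\Psi_z$ is holomorphic and bounded in $\Omega$, so
$\varphi'=O(z^{-2})$. On $\gamma$ we have $\nabla\Psi=qn$ for a real constant $q$.
This gives the first of the identities
\begin{equation}\label{phi}
\varphi=\bar z-iq\overline T,\qquad \varphi'\,T^2=1-q\kappa ,
\end{equation}
and the second one follows by differentiation. Hence
$R=-(\zeta f')^2(\varphi'\circ f)$ is holomorphic in $\D$ and equals
$\rho^2(1-q\kappa)$ on $\So$. Again $R$ is a real constant. If $q\ne0$, we obtain
(\ref{E}) with $b=-R/q$ and $c=-1/q$. If $q=0$, then $\rho$ is constant and
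(\ref{E}) holds with $b=\rho$ and $c=0$.

Conversely, put $q=-1/c$ and $R=b/c$, and let $\varphi\circ f$ be a primitive of
$R/h$. The second identity in (\ref{phi}) holds, and so does the first one for a
suitable primitive. The form $\Re((\bar z-\varphi)dz)$ is closed and vanishes along
$\gamma$. Thus it is exact, and its primitive is the required $\Psi$.

3. Now $R=i\zeta g'(V\circ g)$ is a non-zero real constant, and so $|V|=|R|\rho$ on
$\gamma$. The boundary condition becomes $\kappa=b-c\rho^2$ with
$c=R^2/(2\sigma)>0$, and $b>0$ because $\kappa$ is positive somewhere. This is
(\ref{E}), since $\kappa/\rho=1+\Re(\zeta g''/g')=1-\Re P$. The steps can be
reversed.
\end{proof}

The case $bc\le0$ follows from a Pohozaev identity and the isoperimetric
inequality. Arguments of this kind are known, compare \cite{N}.

\begin{pro}\label{easy}
If $h=-\zeta^2f'$ satisfies (\ref{E}), then
\begin{equation}\label{poh}
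L=2\pi b-2cA .
\end{equation}
If moreover $bc\le0$, then $\gamma$ is a circle.
\end{pro}

\begin{proof}
By (\ref{geom}), $\langle z,n\rangle=-\rho\Re(f/(\zeta f'))$. The function
$f/(\zeta f')$ is holomorphic in $\D$ with value $-1$ at $0$, so
$\int_\gamma\rho^{-2}\langle z,n\rangle ds=2\pi$. We also have
$\int_\gamma\kappa\langle z,n\rangle ds=L$ and
$\int_\gamma\langle z,n\rangle ds=2A$. As $\kappa=b\rho^{-2}-c$, (\ref{poh})
follows.

Assume $bc\le0$. If $b=0$, then $\kappa$ is constant. The case $b<0\le c$ is
impossible, since $\kappa$ is positive somewhere. If $b>0\ge c$, we integrate
(\ref{E}) and use the Cauchy--Schwarz and isoperimetric inequalities:
\[
2\pi L=b\int_0^{2\pi}\!\rho\,dx\int_0^{2\pi}\!\frac{dx}\rho-cL^2
\ \ge\ 4\pi^2b-4\pi cA=2\pi L .
\]
So equality holds in the Cauchy--Schwarz inequality, and $\rho$ is constant.
\end{proof}

To study the case $bc>0$, we associate with $h\in\mathcal H$ and $\alpha\in\C$ the
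system
\begin{equation}\label{S}
DF=\alpha\,(G-F),\qquad DG=(\alpha+1)(F-G)+PG .
\end{equation}

\begin{remark}\rm
If $h=-\zeta^2f'$, then $X=\zeta^\alpha F$ solves
\[
X''-\frac{f''}{f'}X'-\frac{\alpha(\alpha+1)}{\zeta^2}X=0 .
\]
This is the equation for the hyperbolic Gauss maps of a flat surface in
$\mathbb H^3$ with a regular end, see \cite{GMM} and the Appendix of \cite{CMM}.
The number $\alpha$ is one of its exponents at the end. We shall not need the
surface to close up around the end.
\end{remark}

Let $\Pi=\{\Re\alpha\ge-1/2\}\cup\{\infty\}$, which is a closed disc in the Riemann
sphere. The next fact is proved in the Appendix.

\begin{pro}\label{frob}
For $\Re\alpha>-1$, the system (\ref{S}) has a solution $F(\zeta,\alpha)$,
$G(\zeta,\alpha)$ with $F(0,\alpha)=G(0,\alpha)=1$, which is holomorphic in
$\zeta\in\D$, smooth in $\zeta\in\cD$ and holomorphic in $\alpha$. If we set
$F(\zeta,\infty)=G(\zeta,\infty)=\eta(\zeta)$, then $F$ and $G$ are continuous on
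$\cD\times\Pi$.
\end{pro}

The condition (\ref{E}) gives a Hermitian form which is conserved along $\So$. It
plays the role of the boundary matrices of Sklyanin \cite{S}. Riccati equations
without a free parameter have been used before for capillary boundaries, see
\cite{G} and \cite{KSV}.

\begin{pro}\label{null}
Let $h\in\mathcal H$ satisfy (\ref{E}). If $|\zeta|=1$ and $\Re\alpha=-1/2$, then
\begin{equation}\label{circle}
c\rho^2|F|^2-b\,|G|^2-2\rho\Re(\alpha\,G\overline F)=0 .
\end{equation}
\end{pro}

\begin{proof}
For these values of $\alpha$ we have $\alpha+1=-\bar\alpha$, so
$E=\alpha(\alpha+1)=-|\alpha|^2$ is real and negative. For $x\in\R$, put
\[
X=e^{i\alpha x}F(e^{ix},\alpha),\qquad
Y=\frac\alpha\rho\, e^{i\alpha x}G(e^{ix},\alpha).
\]
From (\ref{S}) and $\rho_x=-\rho\Im P$ we obtain
\[
X_x=i\rho Y,\qquad Y_x=\frac{iE}\rho X-i(1-\Re P)Y .
\]
Hence, with $J=\Im(Y\overline X)$,
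\[
(|X|^2)_x=-2\rho J,\qquad (|Y|^2)_x=\frac{2E}\rho J,\qquad
(\Re (Y\overline X))_x=(1-\Re P)J .
\]
By (\ref{E}), the function
\[
H=c|X|^2+\frac bE|Y|^2-2\Re(Y\overline X)
\]
is constant. On the other hand, $H(x+2\pi)=e^{-4\pi\Im\alpha}H(x)$. Thus $H=0$ if
$\Im\alpha\neq0$, and by continuity also if $\alpha=-1/2$. This is (\ref{circle}).
\end{proof}

\begin{cor}\label{nozeros}
If $h\in\mathcal H$ satisfies (\ref{E}) with $bc\neq0$, then $F$ and $G$ have no
zeros on $\cD\times\Pi$.
\end{cor}

\begin{proof}
Suppose that one of them vanishes at a point with $|\zeta|=1$ and
$\Re\alpha=-1/2$. By (\ref{circle}), so does the other one. Then the solution of
the linear system (\ref{S}) vanishes along the whole radius, contrary to
$F(0,\alpha)=1$. As $\eta$ has no zeros, neither $F$ nor $G$ vanishes on
$\So\times\partial\Pi$.

The rest is a standard argument on a bidisc. Let $\Phi$ be $F$ or $G$. The winding
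number of $\Phi(\cdot,\alpha)$ along $\So$ does not depend on
$\alpha\in\partial\Pi$, and it is zero for $\alpha=\infty$. Hence $\Phi$ has no
zeros on $\cD\times\partial\Pi$. Then the winding number of $\Phi(\zeta,\cdot)$
along $\partial\Pi$ does not depend on $\zeta\in\cD$, and it is zero for
$\zeta=0$. Hence $\Phi$ has no zeros on $\cD\times\Pi$.
\end{proof}

\section{Canonical examples}

The examples of this Section are those of \cite{C}, \cite{WC} and \cite{CNK}. We
verify them because we need their constants and their exact range of embeddedness.

\subsection{Rotational examples}

The circle of radius $r$ has $f=r/\zeta$ and $h=r$, so it satisfies (\ref{E})
whenever $b/r-cr=1$. It bounds a capillary hollow vortex for every $\Gamma\neq0$.
It also bounds rotating hollow vortices, and capillary drops with the vortex at the
centre.

\subsection{Examples with $k$ lobes}

Let $k\ge2$ be an integer, $\mu=(k+1)/(k-1)$, and $a\in\C$ with $0<|a|<1/\mu$.
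Differentiating (\ref{fka}), we find
\begin{equation}\label{hka}
h_{k,a}:=-\zeta^2f_{k,a}'=\left(\frac{1-\mu a\zeta^k}{1+a\zeta^k}\right)^2
\in\mathcal H .
\end{equation}

\begin{pro}\label{ex}
The function $h_{k,a}$ satisfies (\ref{E}) exactly for the positive constants
\begin{equation}\label{bc}
b=\frac{k+1}2\,\frac{1-\mu^2y}{1+\mu y},\qquad
c=\frac{k-1}2\,\frac{1-y}{1+\mu y},\qquad\text{where } y=|a|^2 .
\end{equation}
\end{pro}

\begin{proof}
On $\So$, put $\xi=a\zeta^k$, $A_1=|1-\mu\xi|^2$ and $A_2=|1+\xi|^2$. Then
$\rho=A_1/A_2$, and $A_1+\mu A_2$ is the constant $\delta=(1+\mu)(1+\mu y)$. Thus
\begin{equation}\label{A12}
\frac\delta{A_1}=1+\frac\mu\rho,\qquad \frac\delta{A_2}=\rho+\mu .
\end{equation}
From (\ref{hka}),
\[
1-\Re P=1+k\Re\left(\frac{2\mu\xi}{1-\mu\xi}+\frac{2\xi}{1+\xi}\right)
=1+k\,\frac{1-\mu^2y}{A_1}-k\,\frac{1-y}{A_2}.
\]
After substituting (\ref{A12}), the constant term is $1+k(1-\mu)/(1+\mu)=0$, and
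the other two terms give (\ref{bc}). The constants are unique because $\rho$ is not
constant.
\end{proof}

After a rotation we may take $a>0$. Consider the continuous function
\[
\Lambda_k(x)=\frac{\mu^2\sin (k-1)x-\sin (k+1)x}{\sin x},\qquad 0\le x\le\pi/k,
\]
which has $\Lambda_k(0)=2\mu$ and $\Lambda_k(\pi/k)=\mu^2+1$. On $(0,1/\mu)$, the
function $1/a+\mu^2a$ decreases from $\infty$ to $2\mu$, and it takes the value
$\mu^2+1$ at $a=\mu^{-2}$. So there is a unique $a_k\in(0,\mu^{-2}]$ such that
\[
\frac1{a_k}+\mu^2a_k=\max_{[0,\pi/k]}\Lambda_k .
\]
For instance, $a_2=1/9$ and $a_3=(\sqrt2-1)/2$.

\begin{pro}\label{emb}
Let $0<a<1/\mu$. Then $f_{k,a}$ is injective on $\cD$ if and only if $a<a_k$.
\end{pro}

\begin{proof}
The curve $z(x)=f_{k,a}(e^{ix})$ satisfies $z(-x)=\overline{z(x)}$ and
$z(x+2\pi/k)=e^{-2\pi i/k}z(x)$. With $\xi=ae^{ikx}$ we have
\begin{equation}\label{imz}
-|1+\xi|^2\Im z(x)=a\sin x\left(\frac1a+\mu^2a-\Lambda_k(x)\right).
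\end{equation}
If $f_{k,a}$ is injective, then $z(x)\neq z(-x)$ for $0<x\le\pi/k$. The last factor
in (\ref{imz}) is positive at $x=0$, so it is positive on $[0,\pi/k]$. That is,
$a<a_k$.

Conversely, let $a<a_k$. The M\"obius map $(1+\mu^2\xi)/(1+\xi)$ preserves the
upper half-plane, and it is positive at $\xi=\pm a$ because $a<\mu^{-2}$. So its
argument $\vartheta(x)$ vanishes at $0$ and $\pi/k$ and lies in $(0,\pi)$ between
them. For $0<x<\pi/k$, the number $-\arg z=x-\vartheta$ lies in $(-\pi,\pi/k)$ and
has positive sine by (\ref{imz}). Hence it lies in $(0,\pi/k)$.

Thus the arc $z([0,\pi/k])$ avoids $0$ and joins the two sides of the sector
$-\pi/k\le\arg z\le0$ through its interior. It is simple, because $|z|^2$ is a
non-constant M\"obius function of $\cos kx$. Its $2k$ symmetric copies form a
Jordan curve which runs clockwise around $0$. Since $f_{k,a}$ has only one pole in
$\D$, which is simple, the argument principle shows that it maps $\D$ bijectively
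onto the exterior of this curve in the Riemann sphere.
\end{proof}

The curves $f_{k,a}(\So)$ with $k\ge2$ and $0<a<a_k$ will be called the
{\bf canonical examples}.

\begin{teo}\label{exist}
Each canonical example bounds a capillary hollow vortex and a rotating hollow
vortex. Its image by $z\mapsto1/z$ bounds a capillary drop around a point vortex.
\end{teo}

\begin{proof}
The first assertion follows from Theorem \ref{rep} and Propositions \ref{ex} and
\ref{emb}. So does the second one, because $g=1/f_{k,a}$ satisfies
\begin{equation}\label{dual}
\frac1{g'}=\left(\frac{1+\mu^2a\zeta^k}{1-\mu a\zeta^k}\right)^2=h_{k,-\mu a}
\end{equation}
and $\mu a<1/\mu$.
\end{proof}

\section{Characterizations}

We first solve (\ref{E}), without any assumption of embeddedness.

\begin{teo}\label{main}
Let $h\in\mathcal H$ be a non-constant solution of (\ref{E}) with $bc>0$. Then
$h=h(0)\,h_{k,a}$ for some integer $k\ge2$ and some $a\in\C$ with $0<|a|<1/\mu$.
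\end{teo}

\begin{proof}
By Corollary \ref{nozeros}, $m=G/F$ is continuous and without zeros on
$\cD\times\Pi$. It is holomorphic in $\alpha$, and $m(\zeta,\infty)=1$. From
(\ref{S}),
\begin{equation}\label{ric}
Dm=\alpha(1-m^2)+1-m+Pm .
\end{equation}

We begin by finding how $m$ depends on $\alpha$. Fix $\zeta\in\So$, put
$M(\alpha)=b\,m(\zeta,\alpha)/\rho$, and let $\beta>0$ be given by
$\beta(\beta+1)=bc$. On the line $\Re\alpha=-1/2$, (\ref{circle}) says that
$|M|^2+2\Re(\alpha M)=bc$. Since $\alpha+1=-\bar\alpha$ there, we get
\begin{equation}\label{mod}
|\alpha+1-M|^2=|\alpha+1|^2+bc=|\alpha+1+\beta|^2 .
\end{equation}
Therefore
\[
B(\alpha)=\frac{\alpha+1-M(\alpha)}{\alpha+1+\beta}
\]
is continuous on $\Pi$, holomorphic in its interior and of modulus one on
$\partial\Pi$, with $B(\infty)=1$. By reflection, $B$ is a finite Blaschke product
of $\Pi$.

As $M$ does not vanish, the zeros of $B$ are those of the holomorphic function
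$K=1-(\alpha+1)/M$. On the line $\Re\alpha=-1/2$, (\ref{mod}) and $bc>0$ give
\[
\Re\frac1K=1+\Re\frac{\alpha+1}{M-\alpha-1}>0 ,
\]
and so $\Re K>0$. Moreover, $K=-(\rho/b)\,\alpha\,(1+o(1))$ as $\alpha\to\infty$ in
$\Pi$. Consider the boundary of a large half-disc in $\Pi$ centred at $-1/2$. The
argument of $K$ changes by less than $\pi$ along the diameter, and by $\pi+o(1)$
along the arc. Hence $K$ has at most one zero, counted with multiplicity. It follows
that
\[
B=1\qquad\text{or}\qquad B=\frac{\alpha-\alpha_0}{\alpha+1+\bar\alpha_0},
\quad \Re\alpha_0>-1/2 .
\]
In both cases $m(\zeta,\cdot)$ is rational, has at most one pole, which is simple,
and equals $1$ at infinity. That is, for each $\zeta\in\So$ there are $u,v\in\C$
such that
\begin{equation}\label{moeb}
m=1+\frac u{\alpha+v}.
\end{equation}

We now recover $h$. If $m(\cdot,0)=1$ on $\So$, then the same holds on $\D$, and
(\ref{ric}) gives $P=0$. This is excluded, because $h$ is not constant. So there is
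an open arc $I\subset\So$ on which $m(\cdot,0)\neq1$, and hence $u\neq0$.
Evaluating $1/(m-1)=(\alpha+v)/u$ at $\alpha=0$ and $\alpha=1$, we see that $u$ and
$v$ are smooth on $I$. We insert (\ref{moeb}) in (\ref{ric}), with
$D=-i\partial_x$, and obtain
\[
\frac{Du}{\alpha+v}-\frac{u\,Dv}{(\alpha+v)^2}
=P-2u+\frac{u\,(2v-u-1+P)}{\alpha+v}+\frac{u^2v}{(\alpha+v)^2}.
\]
This is an identity in $\alpha$, so
\[
P=2u,\qquad Dv=-uv,\qquad Du=u\,(u+2v-1)\qquad\text{on }I .
\]
In particular, $D\eta=u\eta$ and $D(u+v-1)=u\,(u+v-1)$. Hence there are constants
$v_0,w_0$ with $v=v_0/\eta$ and $u+v-1=w_0\eta$, and
\[
D\eta=w_0\eta^2+\eta-v_0\qquad\text{on }I .
\]
Both sides are holomorphic in $\D$ and continuous on $\cD$, so they agree on
$\cD$. Evaluating at $0$ we find $w_0=v_0-1$, that is,
\[
D\eta=(\eta-1)\big((v_0-1)\eta+v_0\big).
\]
Let $k\ge1$ be the order of the zero of $\eta-1$ at the origin. The lowest order
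terms give $k=2v_0-1$, and so
\begin{equation}\label{ode}
2D\eta=(\eta-1)\big((k-1)\eta+k+1\big).
\end{equation}

If $k=1$, then $\eta=1-a\zeta$ with $0<|a|<1$. On $\So$ this gives
$1-\Re P=(1-|a|^2)|h(0)|/\rho$. As $\rho$ is not constant, (\ref{E}) forces $c=0$,
which is a contradiction.

Thus $k\ge2$. By (\ref{ode}), $\xi=(1-\eta)/(\eta+\mu)$ satisfies $D\xi=k\xi$ near
the origin. Consequently $\xi=a\zeta^k$ with $a\neq0$, and
$\eta=(1-\mu a\zeta^k)/(1+a\zeta^k)$. Finally, $|a|<1/\mu$ because $\eta$ has no
zeros on $\cD$.
\end{proof}

\begin{teo}\label{class}
For a smooth Jordan curve $\gamma$, the following are equivalent:
\begin{enumerate}
\item $\gamma$ bounds a capillary hollow vortex;
\item $\gamma$ bounds a rotating hollow vortex;
\item $\gamma$ satisfies (\ref{problem}) for some $b,c\in\R$;
\item $\gamma$ is a circle or is similar to a canonical example.
\end{enumerate}
\end{teo}

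\begin{proof}
By Section 3, assertion 4 implies 1 and 2. By Theorem \ref{rep}, each of these
implies 3. Assume that 3 holds and that $\gamma$ is not a circle. Then $bc>0$ by
Proposition \ref{easy}, and Theorem \ref{main} applies to $h=-\zeta^2f'$. After a
rotation of $\zeta$ we have $a>0$, and integration shows that $f-h(0)f_{k,a}$ is
constant. Since $f$ is injective on $\cD$, Proposition \ref{emb} gives $a<a_k$.
\end{proof}

\begin{teo}
Up to rotations and dilations about the vortex, a capillary drop around a point
vortex is bounded by the unit circle or by the image of a canonical example under
$z\mapsto1/z$.
\end{teo}

\begin{proof}
By Theorem \ref{rep}, $h=1/g'$ satisfies (\ref{E}) with $b,c>0$. If $h$ is
constant, then $g$ is linear. Otherwise, by Theorem \ref{main} and after a rotation
of $\zeta$, $h$ is a multiple of $h_{k,-\mu a}$ with $0<a<\mu^{-2}$. From
(\ref{dual}) and $g(0)=0$, the map $g$ is a multiple of $1/f_{k,a}$. It is
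injective on $\cD$, so $a<a_k$.
\end{proof}

The \emph{Weber number} of a capillary hollow vortex is
\[
\mathrm{We}=\frac{\Gamma^2}{4\pi^2\sigma r}=\frac{2b}r,\qquad r=\sqrt{A/\pi}.
\]
The circle occurs for every Weber number. The next result counts the other shapes.
Its case $\mathrm{We}\le3$ is the rigidity question studied in \cite{N}.

\begin{cor}
For each Weber number there are, up to similarities, only finitely many
non-circular curves which bound a capillary hollow vortex. Their number of lobes
satisfies $k+1<\mathrm{We}+\mathrm{We}^2/4$. There are none if $\mathrm{We}\le3$,
and there is exactly one if $3<\mathrm{We}\le4$.
\end{cor}

\begin{proof}
By Theorem \ref{class}, we only have to consider the canonical examples. Put
$y=a^2$. The area formula for the Laurent series of $f_{k,a}$, and the mean value
of the second identity in (\ref{A12}), give
\[
r^2=1-(\mu^2-1)^2\,\frac{y\,(k-1+y)}{(1-y)^2},\qquad
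\ell:=\frac L{2\pi}=\frac{(1+\mu)(1+\mu y)}{1-y}-\mu .
\]
Together with (\ref{bc}), the second formula yields $k+1=\ell+b+b\ell/\mu$. Now
$\ell<b$ by (\ref{poh}), and $b<\mathrm{We}/2$ because $r<1$. Hence
\begin{equation}\label{kbound}
k+1<\mathrm{We}+\frac{\mathrm{We}^2}{4\mu}.
\end{equation}
For fixed $k$, $\mathrm{We}^2$ is a rational function of $y$. It is not constant,
since it takes the values $(k+1)^2$ at $y=0$ and $0$ at $y=1$. This proves the
finiteness.

Assume now that $\mathrm{We}\le4$. Then $k\le5$ by (\ref{kbound}). With
$t=\mu(\mu+1)y/(1+\mu y)\in(0,1)$ we have
\[
2b=(k+1)(1-t),\qquad r^2<1-(\mu^2-1)^2(k-1)\,y\le1-\frac{8k}{k^2-1}\,t .
\]
If $k\le4$, it follows that $r<1-t$, and so $\mathrm{We}>k+1$. If $k=5$, then
$r^2<1-\frac53t\le\frac{25}{24}(1-t)^2$, and so $\mathrm{We}>5$. Thus $k=2$ and
$\mathrm{We}>3$. In this case
\[
\mathrm{We}^2=\frac{9(1-9y)^2(1-y)^2}{(1+3y)^2(1-66y-63y^2)},
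\qquad 0<y<\frac1{81}.
\]
The logarithmic derivative of this function is greater than $66-21-3-6>0$. So
$\mathrm{We}$ increases strictly from $3$ to $30\sqrt2/7>4$, and it takes each
value in $(3,4]$ exactly once.
\end{proof}

\begin{remark}\rm
The assumption $\Gamma\neq0$ is what forces the fluid to be at rest at infinity.
Bubbles without circulation in a uniform stream, which correspond to the droplets
of \cite{G} and \cite{KSV}, lead to an irregular end and are not covered by our
results. Neither are configurations of several bubbles.
\end{remark}

\section{Appendix}

Here we prove Proposition \ref{frob}. Put $p=P/2$ and $\nu=2\alpha+1$. Since
$D\eta=p\eta$, the substitution $F=\eta\,(U-W)$, $G=\eta\,(U+W)$ transforms
(\ref{S}) into
\begin{equation}\label{UW}
DU=(p-1)W,\qquad DW+\nu W=p\,U .
\end{equation}
For $\Re\nu>-1$, consider the operators
\[
(\mathcal JU)(\zeta)=\int_0^1t^{\nu-1}p(t\zeta)\,U(t\zeta)\,dt,\qquad
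(\mathcal IW)(\zeta)=\int_0^1\big(p(t\zeta)-1\big)W(t\zeta)\,\frac{dt}t .
\]
Choose $C$ such that $|p|\le C|\zeta|$ and $|p-1|\le C$ on $\cD$. By induction,
\[
\big|\big((\mathcal I\mathcal J)^j1\big)(\zeta)\big|
\le\frac{C^{2j}\,|\zeta|^j}{j!\,(1+\Re\nu)\cdots(j+\Re\nu)} .
\]
Hence $U=\sum_{j\ge0}(\mathcal I\mathcal J)^j1$ and $W=\mathcal JU$ are continuous
on $\cD\times\{\Re\nu>-1\}$, and holomorphic in $\zeta\in\D$ and in $\nu$. They
solve (\ref{UW}) with $U(0)=1$ and $W(0)=0$. The system itself then shows that they
are smooth up to $\So$.

For $\Re\nu\ge0$, the functions $U$ and $W/\zeta$ are bounded uniformly in $\nu$,
and so is $U'$ by (\ref{UW}). Thus $\chi=pU/\zeta$ and $\chi'$ are uniformly
bounded too. An integration by parts gives
\[
W(\zeta)=\zeta\int_0^1t^\nu\chi(t\zeta)\,dt
=\frac\zeta{\nu+1}\left(\chi(\zeta)-\zeta\int_0^1t^{\nu+1}\chi'(t\zeta)\,dt\right).
\]
Therefore $W/\zeta$ and $U-1=\mathcal IW$ are $O(1/|\nu+1|)$, uniformly on $\cD$.
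So $F$ and $G$ converge uniformly to $\eta$ as $\alpha\to\infty$ in $\Pi$, which
completes the proof. \qed

\end{document}
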